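\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Equations of mean curvature type in higher dimensions]{Failure of interior regularity for equations of mean curvature type in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the interior regularity theory of Finn and Simon for equations of mean curvature type
$$\tr\big(A(Du)D^2u\big)=0$$
does not extend from the plane to $\R^n$, $n\ge4$. For $n\geq5$ we construct an equation whose coefficients are $C^\infty$ functions of the unit normal, vertical tangent planes included, and an explicit bounded viscosity solution which is analytic off a line and discontinuous along it. For $n\ge4$ the interior gradient estimate for smooth solutions fails for equations arbitrarily close to the minimal surface equation, with coefficients that miss being Lipschitz in the normal by a logarithmic factor. For coefficients that are Lipschitz in the normal, we prove in every dimension that discontinuity is the only obstruction to regularity.
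\end{abstract}

\keywords{Equations of mean curvature type, interior gradient estimate, viscosity solutions, removable singularities}
\subjclass[2020]{Primary: 35J62, 35B65, 35B45, 35D40}
\maketitle

\section{Introduction}
The interior gradient estimate is the basis of the regularity theory for minimal graphs. It is due to Finn \cite{Fi} in two variables and to Bombieri, De Giorgi and Miranda \cite{BDM} in general. Finn's work already concerned a wider class of equations,
\begin{equation}\label{eq}
\tr\big(A(Du)D^2u\big)=0,
\end{equation}
where the symmetric matrix $A$ is comparable to the coefficient matrix of the minimal surface equation:
\begin{equation}\label{mct}
\lambda\Big(I-\frac{p\otimes p}{1+|p|^2}\Big)\le A(p)\le\Lambda\Big(I-\frac{p\otimes p}{1+|p|^2}\Big),\qquad p\in\R^n,\quad 0<\lambda\le\Lambda.
\end{equation}
These are called equations of \emph{mean curvature type}. For $n=2$, following work of Finn and of Jenkins and Serrin \cite{JS}, Simon \cite{Si2} proved that \eqref{mct} alone implies the interior gradient estimate and Bernstein's theorem; see also \cite[Chapter 16]{GT}.

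In higher dimensions the known results use more structure. Ladyzhenskaya and Ural'tseva \cite{LU} and Simon \cite{Si1} treat equations in divergence form, among them the Euler--Lagrange equations of parametric elliptic functionals. The maximum principle proofs of Korevaar \cite{Ko} and Barles \cite{Ba} rely on the special form of the mean curvature operator, and Clutterbuck's extension to anisotropic flows \cite{Cl} restricts the anisotropy. The recent papers \cite{CLL,Xu} also concern variational operators, and \cite{Mo2} surveys the related Bernstein problems. To our knowledge, it has remained open whether bounded solutions of \eqref{eq}--\eqref{mct} enjoy interior regularity in higher dimensions when there is no variational structure. In this article we show that they do not.

\subsection{Precise setting and results}
For $p\in\R^n$ put
$$W=\sqrt{1+|p|^2},\qquad \nu(p)=\frac{(-p,1)}{W},\qquad E_p\xi=(\xi,p\cdot\xi).$$
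Thus $\nu(p)$ ranges over the open upper hemisphere $\Sp^n_+$, and $E_p$ maps $\R^n$ onto $\nu(p)^\perp$. The \emph{parametric coefficients} of \eqref{eq} are the $(n+1)\times(n+1)$ matrices
$$a(\nu(p))=E_pA(p)E_p^T.$$
With $\Pi_\nu=I-\nu\otimes\nu$, condition \eqref{mct} becomes $\lambda\Pi_\nu\le a(\nu)\le\Lambda\Pi_\nu$. Equation \eqref{eq} says that $a(\nu)$ is orthogonal to the second fundamental form of the graph. The minimal surface equation has $a=\Pi_\nu$. For a smooth parametric functional $\int\Phi(\nu)$ one has $a=D^2\Phi$, which is smooth on the whole sphere.

Viscosity solutions are understood in the usual sense for locally bounded functions: the upper semicontinuous envelope $u^*$ is a subsolution and the lower one $u_*$ is a supersolution. Our main result shows that regularity fails even when $a$ is as smooth as in the variational case.

\begin{thm}\label{T1}
Let $n\ge5$. There are an equation \eqref{eq}--\eqref{mct}, with parametric coefficients $a\in C^\infty(\Sp^n)$, and a bounded viscosity solution $u$ in $B_1$ with the following properties. Outside a diameter of $B_1$, $u$ is a real analytic classical solution. At no point of this diameter does $u$ have a limit.
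\end{thm}

In particular, a line is not a removable singularity for bounded classical solutions. For the minimal surface equation, every relatively closed set of zero $(n-1)$-dimensional measure is removable \cite{DS,Si3}.

The second result concerns the a priori estimate for smooth solutions. Let $\omega:[0,\infty)\to[0,\infty)$ be continuous, increasing, concave and smooth on $(0,\infty)$, with $\omega(0)=0$ and
\begin{equation}\label{osg}
\int_0^1\frac{dr}{\omega(r)}<\infty .
\end{equation}
One may take $\omega(r)=r^\theta$ with $\theta\in(0,1)$, or $\omega(r)=r\log^2r$ near $0$.

\begin{thm}\label{T2}
Let $n\ge4$ and $\varepsilon>0$, and let $\omega$ be as above. There is an equation \eqref{eq}--\eqref{mct} with $A\in C^\infty(\R^n)$ and
$$|a(\nu)-\Pi_\nu|\le\varepsilon,\qquad |a(\nu)-a(\nu')|\le C\omega(|\nu-\nu'|)\qquad(\nu,\nu'\in\Sp^n_+)$$
which has a uniformly bounded sequence of solutions $u_j\in C^\infty(B_1)$ with
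$$u_j(e_n/j)-u_j(-e_n/j)\ge1\qquad\text{for all } j\ge2.$$
Hence no interior gradient bound, and no interior modulus of continuity, holds in terms of $\sup|u|$.
\end{thm}

The last result describes what remains true in every dimension.

\begin{thm}\label{T3}
Let $n\ge2$. Let $A\in C^\infty(\R^n)$ satisfy \eqref{mct}, and suppose that $a$ is Lipschitz on $\Sp^n_+$. There is $\delta>0$, depending only on $n,\lambda,\Lambda$ and the Lipschitz constant of $a$, such that the following hold.
\begin{itemize}
\item[(i)] If $u\in C^2(B_\rho)$ solves \eqref{eq} and $|u(x)-u(y)|\le\delta\rho+L|x-y|$ in $B_\rho$ for some $L\geq0$, then $|Du(0)|\le4(1+L)$.
\item[(ii)] Every continuous viscosity solution of \eqref{eq} is smooth.
\item[(iii)] If $u\in C^2(B_\rho)$ solves \eqref{eq} and $\varepsilon\in(0,1]$, then
$$|Du(0)|^\varepsilon\le C\rho^{-n}\int_{B_\rho}(1+|Du|)^{1+\varepsilon}\,dx,$$
where $C$ depends only on $\varepsilon$ and the same quantities as $\delta$.
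\end{itemize}
\end{thm}

Let us comment on the proofs. In Theorem \ref{T1} we write down the solution first and then find its equation. This strategy was used by Safonov \cite{Sa}, Nadirashvili and Vl\u{a}du\c{t} \cite{NV}, Mooney \cite{Mo1}, and Mooney and Yang \cite{MY}. Our formula is built on the function $(|x|^2-|y|^2)/|(x,y)|$, familiar from \cite{HNY,Mo1}. The closure of our graph contains a vertical planar sector, and the two edges of the sector have opposite slopes. This tilt separates the normals near the upper edge from those near the lower edge, so that one equation can hold near both. The delicate point is that the second fundamental form is not a smooth function of the normal at the equator, even after normalization. We find a frame in which its diagonal entries are. In Theorem \ref{T2} the vertical part is an open piece of the hypersurface, and horizontal translates of that hypersurface trap smooth solutions.

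Theorem \ref{T3}(i) uses the doubling method of Ishii and Lions \cite{IL}, with a reflection as in \cite{LR}. The method is applied twice. A H\"older bound from the first application makes the gradient of the localizing term small in the second; we take this device from Biswas and Topp \cite{BT}. Part (iii) combines the cutoff argument of Trudinger \cite{Tr} with the Alexandrov--Bakelman--Pucci method on submanifolds, in the form used by Brendle \cite{Br}.

\begin{rem}
We record what is not settled here.
\begin{itemize}
\item[(i)] Neither counterexample covers $n=3$, and Theorem \ref{T1} does not cover $n=4$.
\item[(ii)] We do not obtain the solution of Theorem \ref{T1} as a limit of smooth solutions. So we do not decide whether, for Lipschitz $a$, smooth solutions obey a gradient bound in terms of $\sup|u|$ alone. By Theorem \ref{T3}, a sequence violating such a bound can be neither equicontinuous nor bounded in any $W^{1,1+\varepsilon}$.
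\end{itemize}
\end{rem}

Section \ref{S2} collects three preliminary lemmas. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. We write $\kappa,\kappa_0,\kappa_1$ for positive constants; the value of $\kappa$ may change between occurrences.

\section{Parametric setting and preliminaries}\label{S2}
The last coordinate of $\R^{n+1}$ is denoted by $t$, and $\pi:\R^{n+1}\to\R^n$ is the projection that omits it. A field $a$ of symmetric matrices on a subset of $\Sp^n$ is called \emph{admissible} if $a(\nu)\nu=0$ and $a(\nu)$ is positive definite on $\nu^\perp$. Since $E_p\pi$ is the identity on $\nu(p)^\perp$, a continuous admissible field on $\Sp^n$ gives the parametric coefficients of an equation \eqref{eq}--\eqref{mct}, namely the one with
$$A(p)=\pi\,a(\nu(p))\,\pi^T.$$

\begin{lem}\label{Llevel}
Suppose that the graph of $u$ lies in a level set of a $C^2$ function $F$ with $F_t\ne0$. Then $u$ solves \eqref{eq} if and only if $\tr(a(\nu)D^2F)=0$ on the graph, where $\nu$ is the upward unit normal.
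\end{lem}

\begin{proof}
Differentiating $F(x,u(x))=\text{const}$ twice gives $E_p^TD^2F\,E_p=-F_tD^2u$, with $p=Du$. Hence $\tr(aD^2F)=-F_t\tr(AD^2u)$.
\end{proof}

The next lemma produces an equation from a hypersurface.

\begin{lem}\label{Lglue}
Let $\Sigma$ be a hypersurface with unit normal $\nu_\Sigma$, and let $S$ be a field of symmetric matrices on $\Sigma$. Suppose that each $\nu_0\in\overline{\nu_\Sigma(\Sigma)}$ has a neighbourhood $V\subset\Sp^n$ carrying a smooth admissible field $b$, smooth vector fields $e_\pm(\nu)\perp\nu$, and smooth functions $m,s_\pm$ with $s_+>0>s_-$, such that
$$\tr(bS)=m,\qquad S(e_\pm,e_\pm)=s_\pm$$
at all points of $\Sigma$ where $\nu_\Sigma\in V$. Here $b,e_\pm,m,s_\pm$ are evaluated at $\nu_\Sigma$. Then there is a smooth admissible field $a$ on $\Sp^n$ with $\tr(a(\nu_\Sigma)S)=0$ on $\Sigma$.
\end{lem}

\begin{proof}
Shrink $V$ so that $|m|<M$ for some constant $M$. The field
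$$a_V=b+\frac{M-m}{s_+}\,e_+\otimes e_+-\frac{M}{s_-}\,e_-\otimes e_-$$
is smooth and admissible, and $\tr(a_VS)=m+(M-m)-M=0$. On the complement of $\overline{\nu_\Sigma(\Sigma)}$ use $\Pi_\nu$. A partition of unity on $\Sp^n$ combines these fields into $a$.
\end{proof}

If $A$ is smooth, the difference of two $C^2$ solutions satisfies a linear elliptic equation with locally bounded coefficients and no term of order zero. The weak and strong maximum principles therefore apply to it. We also need the following classical facts.

\begin{lem}\label{Ldir}
Let $A\in C^\infty(\R^n)$ satisfy \eqref{mct}, let $B$ be a ball and let $\phi\in C^\infty(\overline B)$. Then \eqref{eq} has a solution $u\in C^2(\overline B)\cap C^\infty(B)$ with $u=\phi$ on $\partial B$. If $v\in C(\overline B)$ is a viscosity solution in $B$, then $|u-v|\le\max_{\partial B}|\phi-v|$.
\end{lem}

\begin{proof}
By \cite[Theorem 13.8]{GT}, existence follows from a uniform $C^1$ bound for $C^{2,\alpha}(\overline B)$ solutions with boundary values $\sigma\phi$, $0\le\sigma\le1$. At each point of $\partial B$ these values lie between two affine functions that agree with them at that point and have uniformly bounded slope. Affine functions are solutions, so $|u(x)-u(y)|\le\kappa|x-y|$ for $y\in\partial B$. The maximum principle for $u(\cdot+h)-u$ extends this to all $y\in B$. Interior smoothness follows from Schauder theory.

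For $k$ large and then all small $\eta>0$, the function $u_\eta=u-\eta e^{kx_1}$ satisfies
$$\tr\big(A(Du_\eta)D^2u_\eta\big)\le\eta e^{kx_1}(\kappa k-\kappa^{-1}k^2)<0 .$$
Thus $v-u_\eta$ has no interior maximum. Letting $\eta\to0$ bounds $v-u$ from above. The lower bound is proved in the same way.
\end{proof}

\section{A discontinuous solution with smooth coefficients}\label{S3}
Let $n\ge5$ and fix $k,l\ge2$ with $k+l=n-1$. Write points of $\R^n$ as $(X,z)$, where $X=(x,y)\in\R^k\times\R^l$. Set
$$J=\begin{pmatrix}I_k&0\\0&-I_l\end{pmatrix},\qquad R=|X|,\qquad\vartheta=\frac XR,\qquad q=\langle J\vartheta,\vartheta\rangle\in[-1,1],\qquad\zeta=z+3R.$$
For $z>0$ define $u(0,z)=0$ and
\begin{equation}\label{defu}
u(X,z)=\frac{\zeta^2q}{R+\sqrt{R^2+\zeta^2q^2}}\qquad(R>0).
\end{equation}
This function is real analytic for $R>0$ and satisfies $|u|<\zeta$. The goal of this section is the following precise form of Theorem \ref{T1}.

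\begin{thm}\label{T31}
There are $\delta_0\in(0,1)$ and a smooth admissible field $a$ on $\Sp^n$ such that $u$ is a viscosity solution of the corresponding equation in the cone $\{R<\delta_0z\}$. Moreover, $u^*(0,z)=z$ and $u_*(0,z)=-z$.
\end{thm}

Let $\Sigma$ be the graph of $u$ over $\{0<R<\delta_0z\}$, with $\delta_0$ to be chosen. By \eqref{defu}, $q(\zeta^2-u^2)=2Ru$. Hence $\Sigma$ lies in the zero set of
$$F(X,z,t)=Rq-\frac{R^2}{\zeta-t}+\frac{R^2}{\zeta+t},\qquad|t|<\zeta.$$
On $\Sigma$ we introduce
$$\alpha=\frac R{\zeta-t},\quad\beta=\frac R{\zeta+t},\quad P=\alpha^2-\beta^2,\quad T=\alpha^2+\beta^2,\quad\mu=3(P-q).$$
The equation $F=0$ and the identity $\alpha^{-1}+\beta^{-1}=2\zeta/R$ give
\begin{equation}\label{ab}
\alpha-\beta=q,\qquad0<\min\{\alpha,\beta\}\le R/\zeta<\delta_0 .
\end{equation}

\begin{lem}\label{Lder}
On $\Sigma$ we have $DF=(2J\vartheta+\mu\vartheta,\,P,\,-T)$. Put $S=R\,D^2F$. For a vector $Y=(\xi+r\vartheta,\eta,\tau)$ with $\xi\perp\vartheta$,
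\begin{equation}\label{hess}
S(Y,Y)=\langle(2J+\mu)\xi,\xi\rangle-2\alpha\big((1-3\alpha)r-\alpha(\eta-\tau)\big)^2+2\beta\big((1-3\beta)r-\beta(\eta+\tau)\big)^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $F=H+f(R,z,t)$ with $H=\langle JX,X\rangle/R$, and let $Q=I-\vartheta\otimes\vartheta$ on $\R^{n-1}$. Direct differentiation gives
$$DH=2J\vartheta-q\vartheta,\qquad R\,D^2H=Q(2J-q)Q,\qquad R\,D^2R=Q.$$
On $\Sigma$, using \eqref{ab},
$$f_R=-2\alpha+3\alpha^2+2\beta-3\beta^2=3P-2q,\qquad f_z=P,\qquad f_t=-T.$$
This gives $DF$. It also gives the first term of \eqref{hess}, which comes from $R\,D^2H+f_R\,R\,D^2R$. If $\ell$ is a linear function of $(R,z,t)$, the Hessian of $R^2/\ell$ in these three variables is $\frac2\ell\big(dR-\frac R\ell\,d\ell\big)^2$. Taking $\ell=\zeta\mp t$ gives the other two terms.
\end{proof}

We now regard $(\vartheta,P,T)$ as independent variables on the $n$-dimensional manifold $\Sp^{n-2}\times\R^2$, with $q=\langle J\vartheta,\vartheta\rangle$ and $\mu=3(P-q)$. Put
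$$N(\vartheta,P,T)=\big((2J+\mu)\vartheta,\,P,\,-T\big),\qquad\Psi=-N/|N|.$$
By Lemma \ref{Lder}, the upward normal of $\Sigma$ is $\Psi(\vartheta,P,T)$. Consider the compact set
$$\cK=\{(\vartheta,\,q|q|,\,q^2):\vartheta\in\Sp^{n-2}\}.$$
On $\cK$ we have $\mu=3q(|q|-1)$, so $|\mu|\le3/4$. In particular $2J+\mu$ is invertible and $N\ne0$ there.

\begin{lem}\label{Lgauss}
$\Psi$ is a diffeomorphism from a neighbourhood $U$ of $\cK$ onto an open subset of $\Sp^n$.
\end{lem}

\begin{proof}
Since $\cK$ is compact, it suffices to show that $\Psi$ is injective on $\cK$ and that $d\Psi$ is injective at each point of $\cK$. Write $\sigma=|q|$.

Suppose that $N=cN'$ at two points of $\cK$, with $c>0$. From $P=cP'$ we see that $q$ and $q'$ have the same sign. If both vanish, then $N=(2J\vartheta,0,0)$ and the points coincide. Otherwise consider the quantity
$$\frac{|(2J+\mu)\vartheta|^2}{T^2}=\frac{4+4\mu q+\mu^2}{\sigma^4}=4\sigma^{-4}-3\sigma^{-2}-6\sigma^{-1}+9,$$
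which takes the same value at both points. Its derivative in $\sigma$ is $\sigma^{-5}(-16+6\sigma^2+6\sigma^3)$, which is negative on $(0,1]$. Hence $q=q'$, $c=1$ and $\mu=\mu'$. Inverting $2J+\mu$ gives $\vartheta=\vartheta'$.

Next let $(\dot\vartheta,\dot P,\dot T)$ lie in the kernel of $d\Psi$ at a point of $\cK$. Then $\dot N=cN$ for some $c\in\R$, that is,
$$\dot P=cP,\qquad\dot T=cT,\qquad(2J+\mu)\dot\vartheta+\dot\mu\,\vartheta=c(2J+\mu)\vartheta.$$
Put $d=\dot\mu/(4-\mu^2)$. Since $(2J+\mu)^{-1}=(2J-\mu)/(4-\mu^2)$, we get $\dot\vartheta=c\vartheta-d(2J-\mu)\vartheta$. The relation $\dot\vartheta\perp\vartheta$ gives $c=d(2q-\mu)$, and then
$$\dot q=2\langle J\vartheta,\dot\vartheta\rangle=-4d(1-q^2).$$
Inserting these in $\dot\mu=3\dot P-3\dot q$ yields
$$0=d\,\big[3P(2q-\mu)+12(1-q^2)-4+\mu^2\big]=d\,\big[8-3\sigma^2-3\sigma^3\big].$$
The last bracket is at least $2$. So $d=c=0$, and the tangent vector vanishes.
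\end{proof}

\begin{proof}[Proof of Theorem \ref{T31}]
Shrink $U$ so that $|\mu|<1$ on it. With $\epsilon=\min\{\alpha,\beta\}$, \eqref{ab} gives
$$P=q|q|+2q\epsilon,\qquad T=q^2+2|q|\epsilon+2\epsilon^2\qquad\text{on }\Sigma.$$
We fix $\delta_0$ so small that the triples $(\vartheta,P,T)$ of all points of $\Sigma$ lie in a compact subset of $U$. Then $\overline{\nu_\Sigma(\Sigma)}\subset\Psi(U)$. By Lemma \ref{Lgauss}, $\vartheta,q,P,T,\mu$ and $N$ are smooth functions of the normal on $\Psi(U)$.

We verify the hypothesis of Lemma \ref{Lglue} at a point $\nu_0\in\Psi(U)$. Since $k,l\ge2$, for every $\vartheta$ there are unit vectors $e_+\in\R^k\times\{0\}$ and $e_-\in\{0\}\times\R^l$ orthogonal to $\vartheta$. We view them in $\R^{n+1}$. They are eigenvectors of $J$, so they are orthogonal to $N$, and \eqref{hess} gives
\begin{equation}\label{signs}
S(e_+,e_+)=\mu+2>0,\qquad S(e_-,e_-)=\mu-2<0 .
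\end{equation}

\emph{Case 1: $q(\nu_0)\ne0$.} On $\Sigma$ we have $\alpha=\frac12(P/q+q)$ and $\beta=\frac12(P/q-q)$ where $q\neq0$. With these expressions, \eqref{hess} defines $S$ as a smooth function of $\nu$ near $\nu_0$. Take $b=\Pi_\nu$. Choose $e_\pm$ as above at $\nu_0$ and extend them as $\Pi_\nu e_\pm$. The signs in \eqref{signs} persist near $\nu_0$.

\emph{Case 2: $q(\nu_0)=0$.} Near $\nu_0$ both the $\R^k$ and the $\R^l$ component of $\vartheta$ are nonzero. Hence $e_\pm$ can be chosen as smooth functions of $\nu$, and \eqref{signs} provides $s_\pm$. It remains to find $b$. Let
$$w=\frac{J\vartheta-q\vartheta}{2(1-q^2)},\qquad v=(w,0,0).$$
Then $w\perp\vartheta$ and $\langle v,N\rangle=1$, so $Y\mapsto\widehat Y=Y-\langle Y,N\rangle v$ maps $\R^{n+1}$ onto $\nu^\perp$. Take an orthonormal frame of $\R^{n+1}$ consisting of $\vartheta$, $e_z$, $e_t$ and a smooth local frame of $\vartheta^\perp\subset\R^{n-1}$. Set
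$$b=\sum_Y\widehat Y\otimes\widehat Y,$$
the sum being taken over the frame. This is a smooth admissible field, and $\tr(bS)=\sum_YS(\widehat Y,\widehat Y)$.

If $Y\in\vartheta^\perp\subset\R^{n-1}$, then $\widehat Y$ lies in the same subspace, and $S(\widehat Y,\widehat Y)=\langle(2J+\mu)\widehat Y,\widehat Y\rangle$ is a smooth function of $\nu$. For $Y\in\{\vartheta,e_z,e_t\}$, formula \eqref{hess} gives
$$S(\widehat Y,\widehat Y)=\langle Y,N\rangle^2\langle(2J+\mu)w,w\rangle+S(Y,Y),$$
where
$$S(\vartheta,\vartheta)=-2q+12P-18(\alpha^3-\beta^3),\qquad S(e_z,e_z)=S(e_t,e_t)=-2(\alpha^3-\beta^3).$$
Finally, \eqref{ab} implies
$$\alpha^3-\beta^3=\tfrac12\,q\,(3T-q^2).$$
Thus $\tr(bS)$ is a smooth function of $\nu$, as required.

Lemmas \ref{Lglue} and \ref{Llevel} now give a smooth admissible field $a$ on $\Sp^n$ for which $u$ is a classical solution in $\{0<R<\delta_0z\}$.

It remains to examine the axis. On $\{y=0,\ x\neq0\}$ we have $q=1$, so
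$$u=\sqrt{R^2+\zeta^2}-R\ge z+2|x|.$$
Together with $|u|<\zeta$, this shows that $u^*(0,z)=z$ and $u^*(x,0,z)\ge u^*(0,z)+2|x|$. Hence no differentiable function touches $u^*$ from above at a point of the axis. Likewise $u\le-z-2|y|$ on $\{x=0,\ y\ne0\}$. So $u_*(0,z)=-z$, and no differentiable function touches $u_*$ from below on the axis. Therefore $u$ is a viscosity solution in the whole cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Restrict $u$ to the ball of radius $\delta_0/4$ centred at $(0,1)$, which lies in the cone. Equation \eqref{eq} is invariant under translations and under $u\mapsto\rho^{-1}u(\rho\,\cdot)$, so we may rescale this ball to $B_1$.
\end{proof}

\section{Failure of the a priori estimate}\label{S4}
In this section $n\ge4$, and points of $\R^n$ are written as $(x,z,y)\in\R^{n-2}\times\R\times\R$. We first build a hypersurface with an open vertical part and then use it as a barrier.

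By \eqref{osg} and the concavity of $\omega$, the formula $\tau=\int_0^{\gamma(\tau)}dr/\omega(r)$ defines an increasing function $\gamma$ on $[0,\infty)$. Extend it by zero to $\tau<0$. Then $\gamma\in C^1(\R)$, $\gamma'=\omega(\gamma)$, and $\gamma$ is smooth and positive on $(0,\infty)$. Put $G(\tau)=\int_0^\tau\gamma$. For $z>0$ define
$$g(z,t)=\sgn(t)\,G(|t|-z),\qquad w(x,z,t)=x_1x_2+g(z,t),\qquad F(x,z,y,t)=w(x,z,t)-y.$$
The function $g$ is $C^2$. It vanishes for $|t|\le z$ and is smooth for $|t|>z$. With $\gamma=\gamma(|t|-z)$,
\begin{equation}\label{gder}
g_t=\gamma,\qquad g_z=-\sgn(t)\,\gamma,\qquad g_{zz}+g_{tt}=2\sgn(t)\,\omega(\gamma).
\end{equation}

\begin{lem}\label{Lcoef}
There are $z_0\in(0,1/4)$ and a continuous admissible field $a$ on $\Sp^n$, smooth on $\Sp^n_+$ and satisfying the two inequalities of Theorem \ref{T2}, such that
$$\tr\Big(a\Big(\frac{DF}{|DF|}\Big)D^2F\Big)=0\qquad\text{whenever }|x|\le z_0,\ z>0,\ |t|\le4z_0 .$$
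\end{lem}

\begin{proof}
Parametrize a neighbourhood of $-e_y$ in $\Sp^n$ by
$$\nu=\frac{(\xi_x,\xi_z,-1,\xi_t)}{\sqrt{1+|\xi|^2}},\qquad\xi=(\xi_x,\xi_z,\xi_t)\in\R^n.$$
The upper hemisphere corresponds to $\xi_t>0$, and $DF/|DF|$ corresponds to $\xi=Dw$. The map $\widetilde E_\xi\eta=(\eta_x,\eta_z,\xi\cdot\eta,\eta_t)$ sends $\R^n$ onto $\nu^\perp$. Let $r=\sqrt{(\xi_z^2+\xi_t^2)/2}$ and define
$$c(\xi)=\xi_z\,\frac{\omega(r)}r,\qquad a_1=\widetilde E_\xi\big(I+c(\xi)(e_1\otimes e_2+e_2\otimes e_1)\big)\widetilde E_\xi^T,$$
with $c=0$ when $r=0$. By \eqref{gder}, $c(Dw)=-\sgn(t)\,\omega(\gamma)$. Since $\widetilde E_\xi^TD^2F\,\widetilde E_\xi=D^2w$, at $\xi=Dw$ we obtain
$$\tr(a_1D^2F)=\Delta w+2c(Dw)\,w_{12}=0 .$$

The function $c$ depends only on $\xi'=(\xi_z,\xi_t)$ and is smooth for $\xi'\ne0$. By concavity, $|c|\le\kappa\,\omega(|\xi'|)$ and $|Dc|\le\kappa\,\omega(|\xi'|)/|\xi'|$. Use the first bound if $|\xi'-\bar\xi'|\ge|\xi'|/2$. Otherwise use the second, and the fact that $\omega(r)/r$ is nonincreasing. In both cases
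$$|c(\xi)-c(\bar\xi)|\le\kappa\,\omega(|\xi-\bar\xi|).$$

At $\xi=0$ we have $a_1=\Pi_\nu$. So for small $\rho_1>0$, the field $a_1$ is admissible and within $\varepsilon$ of $\Pi_\nu$ on $\{|\xi|\le2\rho_1\}$. Let $0\le\chi\le1$ be a smooth function supported in this set and equal to $1$ on $\{|\xi|\le\rho_1\}$. Put $a=\chi a_1+(1-\chi)\Pi_\nu$. Since $r\le\kappa\,\omega(r)$ on bounded intervals, $a$ has the required modulus of continuity. It remains to take $z_0$ so small that $z_0+\sqrt2\,\gamma(4z_0)\le\rho_1$, which gives $|Dw|\le\rho_1$ in the stated region.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the equation given by Lemma \ref{Lcoef}. Put $s=y-x_1x_2$, so that $F=g(z,t)-s$. Let $B$ be a ball centred at $o=(0,z_0,0)$, of radius $\rho\le z_0/2$, so small that $|s|\le G(z_0)$ on $\overline B$.

Fix $h\in(0,\rho)$. The equation $g(z,\tilde\phi)+h\tilde\phi=s$ defines a continuous function $\tilde\phi$ on $\overline B$. It satisfies $|g(z,\tilde\phi)|\le|s|\le G(z_0)$, so $|\tilde\phi|\le z+z_0\le5z_0/2$. Also $|F(\cdot,\tilde\phi)|=h|\tilde\phi|<h$. Approximating $\tilde\phi$ uniformly, we find a polynomial $\phi$ with
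$$|\phi|\le3z_0,\qquad|F(\cdot,\phi)|<h\qquad\text{on }\overline B.$$
Let $u$ be the solution with boundary values $\phi$ given by Lemma \ref{Ldir}. Then $|u|\le3z_0$.

We claim that $f=F(\cdot,u)$ satisfies $|f|<h$ in $B$. Suppose that $f$ attains its maximum $f_0$ over $\overline B$ at an interior point. There $0=f_y=-1+g_tu_y$, so $g_t>0$ and $|u|>z$. Near the corresponding point of the graph, $\{F=f_0\}$ is therefore the graph of a smooth function $v$, with upward normal $DF/|DF|$. By Lemmas \ref{Llevel} and \ref{Lcoef}, $v$ solves \eqref{eq}. Since $F_t>0$, it touches $u$ from above, and the strong maximum principle gives $u=v$ nearby. Thus $\{f=f_0\}$ is open and closed in $B$, and the maximum is also attained on $\partial B$. The same argument applies to the minimum. This proves the claim.

At $o+he_n$ we have $s=h$, so the claim gives $g(z_0,u)>0$ and hence $u>z_0$. In the same way $u(o-he_n)<-z_0$. Take $h=\rho/j$ and put $u_j=\rho^{-1}u(o+\rho\,\cdot)$. Then $|u_j|\le3z_0/\rho$ and
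$$u_j(e_n/j)-u_j(-e_n/j)>2z_0/\rho\geq1.\qedhere$$
\end{proof}

\section{Regularity for Lipschitz parametric coefficients}\label{S5}
Throughout this section the hypotheses of Theorem \ref{T3} are in force. Constants depend only on $n,\lambda,\Lambda$ and the Lipschitz constant of $a$, and in Section \ref{S52} also on $\varepsilon$. By scaling we take $\rho=1$ in parts (i) and (iii).

\subsection{Regularity of continuous solutions}
We begin with the inequality that holds at a maximum of a doubled function.

\begin{lem}\label{Ltwo}
There are $\kappa_0,\kappa_1>0$ with the following property. Let $u$ be a $C^2$ solution, let $\varphi$ and $\psi$ be $C^2$ near the relevant points, and suppose that
$$u(x)-u(y)-\varphi(|x-y|)-\psi(x)$$
has a local maximum at $(\bar x,\bar y)$. Assume that $r=|\bar x-\bar y|>0$, $m=\varphi'(r)\ge1$, $\varphi''(r)\le0$ and $|D\psi(\bar x)|\le\kappa_0$. Then
$$-\varphi''(r)\le\kappa_1\Big(\frac mr\,|D\psi(\bar x)|^2+m^2|D^2\psi(\bar x)|\Big).$$
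\end{lem}

\begin{proof}
Let $e=(\bar x-\bar y)/r$. Then $p_1=Du(\bar x)=me+D\psi$ and $p_2=Du(\bar y)=me$. For all $\xi,\xi'\in\R^n$,
\begin{equation}\label{second}
D^2u(\bar x)(\xi,\xi)-D^2u(\bar y)(\xi',\xi')\le\varphi''\langle\xi-\xi',e\rangle^2+\frac mr\big|(I-e\otimes e)(\xi-\xi')\big|^2+D^2\psi(\xi,\xi).
\end{equation}
Put $\nu_i=\nu(p_i)$ and $\sigma_i=\pi\sqrt{a(\nu_i)}$, so that $\sigma_i\sigma_i^T=A(p_i)$. The field $\sqrt a=(a+\nu\otimes\nu)^{1/2}-\nu\otimes\nu$ is Lipschitz, because $a+\nu\otimes\nu$ is uniformly positive. Also $|D\nu(p)|\le1/W$. Hence, if $\kappa_0\le1/2$,
$$|\sigma_1-\sigma_2|\le\kappa\,|D\psi|/m .$$

The vector $(e,m)$ lies in $\nu_2^\perp$. Choose a unit vector $b\in\nu_2^\perp$ such that $\sqrt{a(\nu_2)}\,b$ is a positive multiple of it. Then $\sigma_2b=ce$ with $c\ge\sqrt\lambda/(\sqrt2\,m)$. Let $O=I-2b\otimes b$, which is orthogonal, and
$$Z=\sigma_1-\sigma_2O=\sigma_1-\sigma_2+2c\,e\otimes b.$$
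For small $\kappa_0$ we have
$$|Z^Te|\ge\sqrt\lambda/m,\qquad|(I-e\otimes e)Z|\le\kappa|D\psi|/m.$$
Apply \eqref{second} to corresponding columns of $\sigma_1$ and $\sigma_2O$, and sum. The left side vanishes by \eqref{eq}, and we obtain
$$0\le\frac{\lambda\varphi''}{m^2}+\frac{\kappa|D\psi|^2}{mr}+\kappa|D^2\psi|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(i)}]
Let $\delta<\min\{1/4,\kappa_0/16\}$, $\ell=\delta/(1+L)$ and $x_0\in B_{1/2}$. Let $h\in C([0,1])\cap C^2((0,1))$ be concave, with $h(0)=0$, $h(1)=2$ and $h'\ge1$. Consider
$$\Phi(x,y)=u(x)-u(y)-\delta\,h(|x-y|/\ell)-\psi(x),\qquad\psi(x)=32\delta|x-x_0|^2,$$
on the compact set $\{|x-x_0|\le1/4,\ |x-y|\le\ell\}$. There $u(x)-u(y)\le2\delta$. Hence $\Phi\le0$ if $|x-x_0|=1/4$, if $|x-y|=\ell$, or if $x=y$.

A positive maximum must therefore occur at an interior point $(\bar x,\bar y)$ with $\sigma=|\bar x-\bar y|/\ell\in(0,1)$. At such a point $m=(1+L)h'(\sigma)\ge1$ and $|D\psi|\le16\delta$. Lemma \ref{Ltwo} gives
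\begin{equation}\label{hineq}
-h''(\sigma)\le\kappa\Big(|D\psi(\bar x)|^2\,\frac{h'(\sigma)}\sigma+\delta^2h'(\sigma)^2\Big).
\end{equation}

First take $h(\sigma)=2\sqrt\sigma$. Then \eqref{hineq} implies $\frac12\sigma^{-3/2}\le\kappa\delta^2\sigma^{-3/2}$, which is false for small $\delta$. So $\Phi\le0$, and evaluating at $x=x_0$ we find
\begin{equation}\label{holder}
u(x_0)-u(y)\le2\delta\sqrt{|x_0-y|/\ell}\qquad\text{for }x_0\in B_{1/2},\ |x_0-y|\le\ell .
\end{equation}

Next take $x_0=0$ and $h(\sigma)=4\sigma-2\sigma^{5/4}$, so that $3/2\le h'\le4$. At a positive maximum, \eqref{holder} gives $\psi(\bar x)\le u(\bar x)-u(\bar y)\le2\delta\sqrt\sigma$. Consequently
$$|D\psi(\bar x)|^2=128\,\delta\,\psi(\bar x)\le256\,\delta^2\sqrt\sigma .$$
Now \eqref{hineq} implies $\frac58\sigma^{-3/4}\le\kappa\delta^2(\sigma^{-1/2}+1)$, which is again false for small $\delta$. Hence $\Phi\le0$. Taking $x=0$ yields $u(0)-u(y)\le4(1+L)|y|$ for $|y|\le\ell$, and the gradient bound follows.
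\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(ii)}]
Let $u$ be a continuous viscosity solution near the closure of a ball $B_{2\rho}$. By Lemma \ref{Ldir}, $u$ is the uniform limit on $\overline B_{2\rho}$ of smooth solutions $u_j$. Uniform continuity gives $L$ such that $|u(x)-u(y)|\le\delta\rho/2+L|x-y|$ on $\overline B_{2\rho}$. For large $j$, part (i) then applies to $u_j$ on every ball of radius $\rho$ centred in $B_\rho$. Thus $|Du_j|\le4(1+L)$ in $B_\rho$. The interior H\"older estimate for the gradient \cite[Theorem 13.6]{GT} and Schauder theory bound all derivatives of $u_j$ locally in $B_\rho$. Hence $u$ is smooth there.
\end{proof}

\subsection{A gradient bound from an integral bound}\label{S52}
Let $u$ be a $C^2$ solution, which is then smooth, and let $\Sigma$ be its graph. Denote by $\nabla$ the covariant derivative of $\Sigma$ and by $h$ its second fundamental form, with $\nabla^2X=h\,\nu$ for the position vector $X$. Put $\cL f=\tr(a(\nu)\nabla^2f)$. The equation reads $\tr(ah)=0$, so $\cL X=0$.

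\begin{lem}\label{Lsub}
There is $k\ge1$ such that $W=\sqrt{1+|Du|^2}$ satisfies $\cL W^k\ge W^k|\nabla\log W|^2$.
\end{lem}

\begin{proof}
Let $\phi=\langle\nu,e_t\rangle=1/W$, and let $Y$ be the tangential part of $e_t$. Then $\nabla\phi=-hY=D_Y\nu$, and the Codazzi equations give $\nabla^2\phi=-\nabla_Yh-\phi\,h^2$. Differentiating $\tr(ah)=0$ along $Y$ shows that $|\tr(a\nabla_Yh)|\le\kappa|h||\nabla\phi|$. Therefore
$$\cL\phi\le\kappa|h||\nabla\phi|-\lambda|h|^2\phi\le\kappa|\nabla\phi|^2/\phi .$$
It follows that $\cL\phi^{-k}\ge k\big(\lambda(k+1)-\kappa\big)\phi^{-k}|\nabla\log\phi|^2$, and we take $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\,{\rm(iii)}]
By exhausting the ball we may assume that $u$ is smooth on $\overline B_1$, and we may assume that $u(0)=0$. Put $\Sigma_1=\Sigma\cap\{|X|<1\}$ and
$$\theta=\frac{\varepsilon}{kn},\qquad\eta=1-|X|^2,\qquad f=\eta^{2/\theta}W^k,\qquad M=\sup_{\Sigma_1}f\geq W(0)^k.$$
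We have $|\nabla\eta|\le2$ and $\cL\eta=-2\tr a$. So Lemma \ref{Lsub} and Young's inequality give
$$\cL f\ge-\kappa f/\eta^2=-\kappa f^{1-\theta}W^{k\theta}\qquad\text{on }\Sigma_1 .$$

For $V\in\R^{n+1}$ with $|V|<M/2$, the function $f-\langle V,X\rangle$ attains its maximum over $\overline{\Sigma_1}$ at a point of $\Sigma_1$. With $s=\langle V,\nu\rangle$, at that point
$$V=\nabla f+s\nu,\qquad sh-\nabla^2f\ge0.$$
The map $(X,s)\mapsto\nabla f+s\nu$ has Jacobian $|\det(sh-\nabla^2f)|$. Since $\tr\big(a(sh-\nabla^2f)\big)=-\cL f$, the arithmetic--geometric mean inequality bounds this Jacobian by $\kappa M^{n(1-\theta)}W^\varepsilon$ wherever $sh-\nabla^2f\ge0$. As $|s|<M/2$, the area formula yields
$$M^{n+1}\le\kappa\,M^{1+n(1-\theta)}\int_{\Sigma_1}W^\varepsilon\,d\mathcal H^n .$$
Hence
$$W(0)^\varepsilon\le M^{n\theta}\le\kappa\int_{B_1}W^{1+\varepsilon}\,dx.\qedhere$$
\end{proof}

\begin{thebibliography}{99}
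\bibitem{Ba} G. Barles, Interior gradient bounds for the mean curvature equation by viscosity solutions methods, \emph{Differential Integral Equations} 4 (1991), 263--275.
\bibitem{BT} A. Biswas and E. Topp, Interior $C^{1,\alpha}$ regularity of mixed local-nonlocal $(p,q)$-energy minimizers for $p\le sq$, arXiv preprint, December 2025.
\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche, \emph{Arch. Rational Mech. Anal.} 32 (1969), 255--267.
\bibitem{Br} S. Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space, \emph{J. Amer. Math. Soc.} 34 (2021), 595--603.
\bibitem{CLL} L. Chen, J. Lan and H. Liu, Anisotropic minimal surface equation with Dirichlet boundary condition, arXiv:2607.17853.
\bibitem{Cl} J. Clutterbuck, Interior gradient estimates for anisotropic mean-curvature flow, \emph{Pacific J. Math.} 229 (2007), 119--136.
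\bibitem{DS} E. De Giorgi and G. Stampacchia, Sulle singolarit\`a eliminabili delle ipersuperficie minimali, \emph{Atti Accad. Naz. Lincei Rend.} 38 (1965), 352--357.
\bibitem{Fi} R. Finn, On equations of minimal surface type, \emph{Ann. of Math.} 60 (1954), 397--416.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{HNY} Q. Han, N. Nadirashvili and Y. Yuan, Linearity of homogeneous order-one solutions to elliptic equations in dimension three, \emph{Comm. Pure Appl. Math.} 56 (2003), 425--432.
\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.
\bibitem{JS} H. Jenkins and J. Serrin, Variational problems of minimal surface type I, \emph{Arch. Rational Mech. Anal.} 12 (1963), 185--212.
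\bibitem{Ko} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, \emph{Proc. Sympos. Pure Math.} 45, Part 2 (1986), 81--89.
\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, Local estimates for gradients of solutions of non-uniformly elliptic and parabolic equations, \emph{Comm. Pure Appl. Math.} 23 (1970), 677--703.
\bibitem{LR} T. Lindvall and L. C. G. Rogers, Coupling of multidimensional diffusions by reflection, \emph{Ann. Probab.} 14 (1986), 860--872.
\bibitem{Mo1} C. Mooney, Minimizers of convex functionals with small degeneracy set, \emph{Calc. Var. Partial Differential Equations} 59 (2020).
\bibitem{Mo2} C. Mooney, Bernstein theorems for nonlinear geometric PDEs, arXiv:2407.11903.
\bibitem{MY} C. Mooney and Y. Yang, The anisotropic Bernstein problem, \emph{Invent. Math.} 235 (2024), 211--232.
\bibitem{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, Nonclassical solutions of fully nonlinear elliptic equations, \emph{Geom. Funct. Anal.} 17 (2007), 1283--1296.
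\bibitem{Sa} M. V. Safonov, Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients, \emph{Math. USSR-Sb.} 60 (1988), 269--281.
\bibitem{Si1} L. Simon, Interior gradient bounds for non-uniformly elliptic equations, \emph{Indiana Univ. Math. J.} 25 (1976), 821--855.
\bibitem{Si2} L. Simon, Equations of mean curvature type in 2 independent variables, \emph{Pacific J. Math.} 69 (1977), 245--268.
\bibitem{Si3} L. Simon, On a theorem of de Giorgi and Stampacchia, \emph{Math. Z.} 155 (1977), 199--204.
\bibitem{Tr} N. S. Trudinger, Local estimates for subsolutions and supersolutions of general second order elliptic quasilinear equations, \emph{Invent. Math.} 61 (1980), 67--79.
\bibitem{Xu} F. Xu, Improved interior gradient estimates for the mean curvature equation under nonlinear assumptions, arXiv:2602.11991.
\end{thebibliography}

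\end{document}
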